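# Superrigidity without integrability, and isometric actions of Sp(k,l) in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a noncompact simple Lie group with finite center and property (T). We prove that a smooth $G$-action with a dense orbit that preserves a complete pseudo-Riemannian metric of finite volume is, up to a finite cover, an action by translations on a double coset space. There is no bound on the dimension and no analyticity assumption. The main tool is a cocycle superrigidity theorem, valid also for $Sp(n,1)$ and $F_4^{-20}$, with no hypothesis on integrability or on the algebraic hull.

## 1. Introduction

Throughout, $G$ is a connected noncompact simple Lie group with finite center whose Lie algebra $\mathfrak g$ is not isomorphic to any $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$. The last condition is equivalent to property (T). It holds for $Sp(k,l)$ when $k,l\ge1$ and $k+l\ge3$. We write $\tilde G$ for the universal cover.

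### Known results

Sedano-Mendoza [SM, Theorem 1.4] studied analytic isometric actions of $Sp(k,l)$ with a dense orbit on a complete pseudo-Riemannian manifold $M$ of finite volume. He assumed $\dim M\le n(2n+5)$, where $n=k+l\ge3$. He proved that either $\tilde M$ is a product $Sp(k,l)\times N$, or $M$ is finitely covered by $Sp(1)\backslash H/\Gamma$ with $H=Sp(k+1,l)$ or $Sp(k,l+1)$.

Similar theorems for other groups are due to Ólafsson, Quiroga-Barranco and Roblero-Méndez [OQ, QR]. Quiroga-Barranco [Q3] gave a general version, for analytic actions with $\dim M<2\dim G$ and under further conditions. The results of [Q1, Q2] have no dimension bound, but restrict the signature or assume that the normal bundle of the orbits is integrable.

In higher rank, Damjanović, Spatzier, Vinhage and Xu [DSVX] obtain double coset models under partial hyperbolicity and accessibility hypotheses. Rodriguez Hertz and Wang [RW] show that analytic, ergodic, volume-preserving actions of higher-rank lattices on compact manifolds are homogeneous on an open set of full volume. These two works need no invariant geometric structure, but do not treat rank one or noncompact manifolds.

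### New results

**Theorem A.** *Let $G$ act smoothly with a dense orbit on a connected manifold $M$. Suppose that it preserves a geodesically complete $C^\infty$ linear connection $\nabla$, a smooth positive density $m$ of finite mass, and a finite (possibly empty) set $\mathcal T$ of smooth tensor fields. Then there are a connected Lie group $S$, a compact subgroup $L$, a lattice $\Lambda<S$, and a homomorphism $\rho:\tilde G\to S$ centralizing $L$, such that:*

1. *$\tilde M=S/L$, and $S$ preserves the lifts of $\nabla$, $m$ and $\mathcal T$;*
2. *the lifted action is $g\cdot sL=s\rho(g)^{-1}L$;*
3. *$\Lambda$ is a subgroup of finite index in the deck group, so $\Lambda\backslash S/L\to M$ is a finite equivariant covering.*

*Moreover, $m$ is ergodic.*

In particular, this applies to every smooth isometric action of $Sp(k,l)$ with a dense orbit on a complete pseudo-Riemannian manifold of finite volume. Compared with [SM, Theorem 1.4], it removes the dimension bound and analyticity, and it allows more general groups and structures. It also shows that the product case, in which $N$ was left undetermined, is a double coset space. Section 7 recovers the list of [SM] and shows that the excluded groups give counterexamples.

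The proof needs superrigidity for the derivative cocycle, which has no a priori integrability when $M$ is noncompact. Zimmer's theorem [Z1] requires higher rank and a semisimple algebraic hull. Zimmer [Z2] and Fisher–Margulis [FM] removed the hypothesis on the hull for integrable cocycles; the question for general cocycles is recorded in [W, Remark 1.7]. For $Sp(n,1)$ and $F_4^{-20}$, the theorem of Corlette–Zimmer [CZ] and the extension announced by Fisher–Hitchman [FH] assume square integrability. We remove these hypotheses.

**Theorem B.** *Let $G$ act ergodically on a standard probability space $(\Omega,\mu)$, preserving $\mu$. Let $J\le GL_N(\mathbb R)$ be a real algebraic group, and let $\alpha:G\times\Omega\to J$ be any Borel map with $\alpha(gh,\omega)=\alpha(g,h\omega)\alpha(h,\omega)$. Then there are a Borel map $b:\Omega\to J$, a continuous homomorphism $\pi:\tilde G\to J$, and a compact subgroup $K_0\le J$ centralizing $\pi(\tilde G)$, such that*
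$$b(g\omega)^{-1}\alpha(g,\omega)b(\omega)\in\pi(g)K_0$$
*for all $g\in\tilde G$ and all $\omega$ in an invariant conull set.*

### Method

As in [CZ, FH], we look for an equivariant family of totally geodesic maps into $Y=GL_N(\mathbb R)/O(N)$. The difficulty is that there is no family of finite energy to start from. The new idea is to replace $Y$ by a warped product $\mathbb R\times Y$ in which such a family exists. We then run a discrete energy descent while shrinking $Y$. Property (T) and a Bochner formula make the extra coordinate constant in the limit.

The Bochner formula is Matsushima's, in the nonlinear form of [MSY, JY]. The descent uses resolvents as in [J]. The use of superrigidity together with Ratner's theorems on a principal bundle goes back to [Z3, LMZ].

We use the following standard facts.

* **Borel density.** A $\tilde G$-invariant probability measure on a finite-dimensional representation, or on its projective space, is carried by the fixed points.
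* **Moore's theorem.** In an ergodic probability-preserving action of $\tilde G$, every nontrivial Ad-unipotent one-parameter subgroup is ergodic.
* **Ratner's theorems** [R]. Let $\Gamma_0$ be a discrete subgroup of a connected Lie group $H$. An ergodic invariant probability of an Ad-unipotent flow on $\Gamma_0\backslash H$ is carried by one orbit of the identity component of its stabilizer. Moreover, only countably many closed connected subgroups $S\le H$ have the property that $S\cap\Gamma_0$ is a lattice in $S$ and some $\mathrm{Ad}_H$-unipotent one-parameter subgroup of $S$ is ergodic on $(S\cap\Gamma_0)\backslash S$.

## 2. Sections and a Bochner inequality

In Sections 2–5, fix $\alpha$ as in Theorem B and regard it as $GL_N(\mathbb R)$-valued. Let $X=G/K$ be the symmetric space, with base point $o$ and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$.

We identify the tangent space of $Y$ at its base point with the space $\mathrm{Sym}$ of symmetric matrices, with the trace form. On both $X$ and $Y$ the curvature is $R(a,b)c=-[[a,b],c]$, and the curvature operator is nonpositive.

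Let $Z$ be a Hadamard manifold with an isometric action of $GL_N(\mathbb R)$. For a Borel family of maps $u_\omega:X\to Z$, put
$$u^g_\omega(x)=\alpha(g,\omega)^{-1}u_{g\omega}(gx).$$
A **section** of $Z$ is a Borel family of smooth maps, defined on an invariant conull set, with $u^g=u$ for all $g\in G$.

It is enough to have $u^g=u$ almost everywhere for each $g$. Indeed, the set of $\omega$ for which $g\mapsto u^g_\omega$ is essentially constant is then invariant and conull, and the essential values form a section.

A family of functions is **invariant** if $\varphi_{g\omega}(gx)=\varphi_\omega(x)$. Invariant vector fields are defined likewise. For invariant $\varphi$, the law of $\varphi_\omega(x)$ does not depend on $x$. We write $\mathbb E\varphi$, $\operatorname{Var}\varphi$ and $\|\varphi\|_2$ for its mean, variance and $L^2$ norm. The energy and tension of a section are
$$E(u)=\mathbb E|du|^2,\qquad \tau(u)=\operatorname{tr}\nabla du .$$

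**Lemma 1.**

(a) *If $\varphi\in L^2$ is invariant and smooth, then $\operatorname{Var}\varphi\le C\,\mathbb E|\nabla\varphi|^2$. If $E(u)<\infty$, then $\operatorname{Var}|du|\le C\,\mathbb E|\nabla du|^2$. Here $C$ depends only on $G$.*

(b) *Let $W$ be an invariant smooth vector field with $\mathbb E|W|<\infty$. If $\operatorname{div}W\ge\varphi$ with $\varphi$ invariant and integrable, then $\mathbb E\varphi\le0$.*

*Proof.* (a) We have $\varphi_{g^{-1}\omega}(o)=\varphi_\omega(go)$. Integration along a geodesic gives
$$\|\varphi_\cdot(go)-\varphi_\cdot(o)\|_{L^2(\mu)}\le d(o,go)\,\|\nabla\varphi\|_2 .$$
Apply property (T) to the functions of mean zero in $L^2(\mu)$. The same proof works for $|du|$, whose variation along a geodesic is at most the integral of $|\nabla du|$.

(b) The vector $\int W_\omega(x)\,d\mu$ is fixed by the stabilizer of $x$, so it vanishes. Test the inequality against a nonnegative $\eta\in C_c^\infty(X)$, integrate by parts, and average over $\omega$. ∎

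Regard $\mathfrak k$ as a subalgebra of $\mathfrak{so}(\mathfrak p)=\Lambda^2\mathfrak p$, with norm $|A|^2=\frac12\operatorname{tr}(A^tA)$. Let $(A^a)$ be an orthonormal basis of $\mathfrak k$.

**Lemma 2.** *There is $\kappa<1$ such that $\sum_a\operatorname{tr}(A^ahA^ah)\le\kappa\operatorname{tr}(h^2)$ for every symmetric endomorphism $h$ of $\mathfrak p$.*

*Proof.* The operator $h\mapsto\sum A^ahA^a$ is $-\sum A^a\otimes A^a$ on $\mathfrak p\otimes\mathfrak p$. By the formula for Casimir eigenvalues, its largest eigenvalue on a tensor product of irreducible modules with highest weights $\lambda,\lambda'$ is $\langle\lambda,\lambda'\rangle$. So it suffices to show that $|\lambda|<1$ for every weight $\lambda$ of $\mathfrak p_{\mathbb C}$.

For $A$ in a maximal torus of $\mathfrak k$ we have $|A|^2=\frac12\sum_\lambda\lambda(A)^2$, counting multiplicities. Weights come in pairs $\pm\lambda$. Hence $|\lambda|\le1$, and equality forces $\mathfrak k$ to contain an endomorphism of rank two.

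For $\mathfrak{sp}(n,1)$ with $n\ge2$, the weights are $\pm a_i\pm b$, and $|\lambda|^2=\frac12+\frac1{2n}$. For $\mathfrak f_4^{-20}$, they are $\frac12(\pm a_1\pm a_2\pm a_3\pm a_4)$, and $|\lambda|^2=\frac12$.

Suppose now that the real rank is at least two, and that some $A\in\mathfrak k$ acts by $v\mapsto\langle v,x\rangle y-\langle v,y\rangle x$ with $x,y$ orthonormal. Choose a maximal abelian subspace $\mathfrak a\ni x$, with restricted root decomposition $\mathfrak p=\mathfrak a\oplus\bigoplus_{\beta>0}\mathfrak p_\beta$.

Then $y=[A,x]\perp\mathfrak a$, so $[A,v]=\langle v,x\rangle y$ for $v\in\mathfrak a$. The $\mathfrak p_\beta$-component of $[A,v]$ is $\beta(v)$ times a fixed vector. Therefore $y\perp\mathfrak p_\beta$ unless $\beta$ is proportional to $x$.

The half-turn $k\in\exp(\mathbb RA)$ fixes $\{x,y\}^\perp$ pointwise and acts on $\mathfrak a$ as the reflection in $x^\perp$. By irreducibility of the root system, some root $\beta$ is neither proportional nor orthogonal to $x$. Then $k$ fixes $\mathfrak p_\beta$ although $k\beta\ne\pm\beta$, a contradiction. ∎

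**Lemma 3.** *Suppose that $Z$ has nonpositive curvature operator. Then every section of finite energy satisfies*
$$\mathbb E|\nabla du|^2+\operatorname{Var}|du|\le C\,\mathbb E|\tau(u)|^2,$$
*where $C$ depends only on $G$.*

*Proof.* In an orthonormal frame write $u_i=du(e_i)$ and $u_{jk}=\nabla du(e_j,e_k)$. The Ricci identity is
$$\nabla_iu_{jk}-\nabla_ju_{ik}=R^Z(u_i,u_j)u_k-du(R^X(e_i,e_j)e_k).\tag{1}$$
The orthogonal projection of $\Lambda^2\mathfrak p$ onto $\mathfrak k^\perp$ defines the parallel tensor
$$Q_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}-\sum_aA^a_{ij}A^a_{kl}.$$
Put $W_i=\sum Q_{ijkl}\langle u_{jk},u_l\rangle$. Then
$$\operatorname{div}W=\sum Q_{ijkl}\langle u_{jk},u_{il}\rangle+\tfrac12\sum Q_{ijkl}\langle\nabla_iu_{jk}-\nabla_ju_{ik},u_l\rangle .$$
Substitute (1). The $R^X$ term vanishes, because the curvature operator of $X$ kills $\mathfrak k^\perp$. The $R^Z$ term is nonnegative, because $Q\ge0$ and the curvature operator of $Z$ is nonpositive. Lemma 2, applied to each component of $\nabla du$, gives
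$$\operatorname{div}W\ge(1-\kappa)|\nabla du|^2-|\tau(u)|^2,\qquad |W|\le C|du||\nabla du|.$$

We may assume that $\tau(u)\in L^2$. Test against $\eta^2$ with $\eta\in C_c^\infty(X)$, and absorb the term containing $W$. This gives
$$\int\eta^2|\nabla du|^2\le C\int\big(\eta^2|\tau(u)|^2+|\nabla\eta|^2|du|^2\big).$$
Averaging over $\omega$ shows that $\mathbb E|\nabla du|^2<\infty$, and hence $\mathbb E|W|<\infty$. Now apply Lemma 1. ∎

## 3. Constructing sections

**Lemma 4.** *For every section $v$ of $Z$ with finite energy, there is a section $u$ with*
$$|\tau(u)|=d(u,v),\qquad E(u)+\mathbb E\,d^2(u,v)\le E(v).$$

*Proof.* Choose a cocompact lattice $\Theta<G$ with torsion-free image in $\operatorname{Ad}G$, and a bounded fundamental domain $\mathcal D\subset X$. Consider measurable families $u_\omega\in H^1_{\rm loc}(X,Z)$ with $u^\gamma=u$ for all $\gamma\in\Theta$. Among them we minimize
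$$I(u)=\frac1{\operatorname{vol}\mathcal D}\int_\Omega\int_{\mathcal D}\big(|du_\omega|^2+d^2(u_\omega,v_\omega)\big).$$

*Existence.* Energy is convex under geodesic interpolation and lower semicontinuous under $L^2$ convergence [KS]. The midpoint $u''$ of two families $u,u'$ therefore satisfies
$$I(u'')\le\tfrac12I(u)+\tfrac12I(u')-\frac1{4\operatorname{vol}\mathcal D}\int_\Omega\int_{\mathcal D}d^2(u,u').$$
So a minimizing sequence is Cauchy in $L^2$. By Fatou's lemma its limit $u$ is a minimizer. In particular $I(u)\le I(v)=E(v)$.

*Regularity.* Let $B\subset X$ be a ball whose distinct $\Theta$-translates have disjoint closures. By the same convexity, $\int_B(|du'|^2+d^2(u',v_\omega))$ has a unique minimizer $u'$ with the boundary values of $u_\omega$. It depends measurably on $\omega$, by measurable selection. Making this replacement on all translates of $B$ gives an admissible family. Hence almost every $u_\omega$ already minimizes on $B$, and thus on each ball of a countable cover of $X$.

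Fix $p\in Z$. Varying $u_\omega$ along geodesics towards $p$, as in [GS, §2], gives the weak inequality
$$\Delta d^2(p,u)\ge2\langle\exp_u^{-1}p,\exp_u^{-1}v\rangle\ge-d^2(p,v).$$
Thus $u_\omega$ is locally bounded. By Schoen–Uhlenbeck [SU, Theorem IV and its corollary], a bounded local minimizer of energy plus a smooth potential, with values in a manifold of nonpositive curvature, is smooth. So $u_\omega$ is a smooth solution of
$$\tau(u)=-\exp_u^{-1}v.\tag{2}$$

*Equivariance.* For $g\in G$, the family $u^g$ also solves (2), because $v^g=v$. The function $d^2$ is convex on $Z\times Z$, and $\frac12d^2(\cdot,p)$ has Hessian at least $1$. Consequently
$$\Delta d^2(u,u^g)\ge2d^2(u,u^g).$$
So $D(x)=\int d^2(u_\omega(x),u^g_\omega(x))\,d\mu$ satisfies $\Delta D\ge2D$ weakly.

The integrals of $D$ over unit balls are uniformly bounded. This follows from $d(u,u^g)\le d(u,v)+d(u^g,v^g)$, $I(u)<\infty$ and cocompactness of $\Theta$. Convolution with a smooth, nonnegative, compactly supported radial kernel gives a bounded smooth nonnegative function satisfying the same inequality. It vanishes by the Omori–Yau maximum principle. Hence $u^g=u$ almost everywhere. ∎

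**Lemma 5.** *The space $Y$ has a section, possibly of infinite energy.*

*Proof.* Put $a_\omega(g)=\alpha(g^{-1},\omega)^{-1}$. Then
$$a_{h\omega}(hg)=\alpha(h,\omega)a_\omega(g),\qquad a_\omega(gh)=a_\omega(g)\,a_{g^{-1}\omega}(h).$$
Fix a compact neighborhood $B$ of $e\in G$. Let $R(\omega)$ be the least positive integer $R$ such that the set
$$B_\omega=\{h\in B:\|a_\omega(h)^{\pm1}\|\le R\}$$
has at least two thirds of the Haar measure of $B$.

If $g'$ is close enough to $g$, then $gB_{g^{-1}\omega}$ meets $g'B_{g'^{-1}\omega}$. Therefore
$$\|a_\omega(g')\|\le\|a_\omega(g)\|\,R(g^{-1}\omega)\,R(g'^{-1}\omega).$$
So $\hat a_\omega(g)=a_\omega(g)/R(g^{-1}\omega)$ is locally bounded in $g$.

Identify $Y$ with the positive definite matrices by $aO(N)\mapsto aa^t$. For any nonzero $\eta\ge0$ in $C_c^\infty(X)$, the formula
$$f_\omega(x)=\int_G\eta(g^{-1}x)\,\hat a_\omega(g)\hat a_\omega(g)^t\,dg$$
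defines a section. ∎

Given a smooth positive convex function $w$ on $\mathbb R$ and $t>0$, let $Z_t$ be $\mathbb R\times Y$ with the metric
$$dr^2+t\,w(r)^2g_Y .$$
It is complete and simply connected, and $GL_N(\mathbb R)$ acts on it isometrically. Its curvature operator is block diagonal. It equals $-w''/w$ on $\partial_r\wedge TY$, and $\mathcal R_Y/(tw^2)-(w'/w)^2$ on $\Lambda^2TY$, where $\mathcal R_Y$ is the curvature operator of $Y$. So Lemmas 3 and 4 apply to $Z_t$, with constants independent of $t$.

A section $u=(r,f)$ has energy
$$E_t(u)=\mathbb E|\nabla r|^2+t\,\mathbb E\big(w(r)^2|df|^2\big).$$
The two components of $\nabla du$ are
$$\nabla dr-t\,ww'f^*g_Y,\qquad \nabla df+\frac{w'}w(dr\otimes df+df\otimes dr).\tag{3}$$

**Lemma 6.** *One can choose $w$ so that, for every $\varepsilon>0$, there are $t_0\in(0,1)$ and a section $u_0=(r_0,f_0)$ with $\|r_0\|_2^2+E_{t_0}(u_0)\le\varepsilon$.*

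*Proof.* Take $f_0$ from Lemma 5, and put $\varphi(x)=\max_{\bar B(x,1)}|df_0|$. Choose $1\le R_j\uparrow\infty$ with $\mu(\varphi>R_j)\le2^{-j}$. Choose $w$ smooth, positive and convex, with
$$w\le1/R_{2j}\quad\text{on }(-\infty,1-j],\qquad j\ge1 .$$
Such a $w$ is obtained by integrating twice, from $-\infty$, a small positive function of sufficiently fast decay.

For $k\ge1$ let $n_k=\#\{j>k:\varphi>R_j\}$. Then $\mathbb E n_k^2\to0$. Let $r_0$ be the convolution of $-n_k$ with a fixed smooth radial probability kernel supported in radius $1$. For large $k$ we have $\mathbb E(r_0^2+|\nabla r_0|^2)\le\varepsilon/2$.

If $|df_0|(x)>R_{k+j}$, then $n_k\ge j$ on $B(x,1)$, so $r_0(x)\le-j$. Hence
$$w(r_0)|df_0|\le R_{k+j}/R_{2j}\qquad\text{where }-j<r_0\le1-j .$$
The right side is bounded in $j$. So $w(r_0)|df_0|$ is bounded, and any sufficiently small $t_0$ works. ∎

Fix this $w$.

**Lemma 7.** *There is $C_1$, independent of $t$, with the following property. If $u=(r,f)$ is a section of $Z_t$ with finite energy and $\|r\|_2\le1$, then*
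$$\mathbb E|\nabla r|^2\le C_1\big(E_t(u)^2+\mathbb E|\tau(u)|^2\big).$$

*Proof.* Write $A=\mathbb E|\nabla r|^2$, $E=E_t(u)$, $D=\mathbb E|\tau(u)|^2$ and $\sigma=r-\mathbb Er$. We may assume $D<\infty$. Fix a smooth function $\chi$ supported in $[-1,1]$, with $\chi(s)=s$ near $0$.

By (3), $|\Delta r|\le|\tau(u)|+C|du|^2$ wherever $|r|\le2$. Also $|\chi(s)|+|1-\chi'(s)|\le C\min(|s|,1)$. Therefore
$$\operatorname{div}(\chi(\sigma)\nabla r)\ge|\nabla r|^2-C\min(|\sigma|,1)\big(|du|^2+|\tau(u)|\big).$$
Use the bound $|du|^2\le2E+2(|du|-\mathbb E|du|)^2$. Lemmas 1 and 3 give
$$A\le C(E+\sqrt D)\|\sigma\|_2+C\operatorname{Var}|du|\le C(E+\sqrt D)\sqrt A+CD .$$
This implies the claim. ∎

## 4. An algebraic inequality

For $\phi\in\operatorname{Hom}(\mathfrak p,\mathrm{Sym})$ define $\Psi(\phi)\in\operatorname{Hom}(\Lambda^2\mathfrak p\otimes\mathfrak p,\mathrm{Sym})$ by
$$\Psi(\phi)(x,y,z)=[[\phi x,\phi y],\phi z]-\phi[[x,y],z].$$
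For a map $f:X\to Y$, identity (1) reads
$$\nabla_if_{jk}-\nabla_jf_{ik}=-\Psi(df)_{ijk}.\tag{4}$$

A linear map from $\mathfrak p$ to a Lie algebra $\mathfrak l$ that preserves triple brackets extends uniquely to a homomorphism $\mathfrak g\to\mathfrak l$. To see this, let $\mathfrak p'$ be its graph. The perfect Lie algebra $\mathfrak p'+[\mathfrak p',\mathfrak p']$ projects onto $\mathfrak g$. The kernel lies in $[\mathfrak p',\mathfrak p']$, so its bracket with $\mathfrak p'$ lies both in $\mathfrak p'$ and in the kernel, and is zero. Thus the kernel is central. It vanishes because central extensions of $\mathfrak g$ split.

**Lemma 8.** *For every $e_0\ge0$ there are $\gamma>0$ and a $K\times O(N)$-equivariant polynomial map $\Phi$, with the same source and target as $\Psi$, such that*
$$|\phi|^2-e_0\le\langle\Psi(\phi),\Phi(\phi)\rangle\qquad\text{whenever }\big||\phi|^2-e_0\big|\le\gamma .$$

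*Proof.* Suppose that $\Psi(\phi)=0$ and $d_\phi\Psi(\psi)=0$. Apply the extension property to $\phi+\epsilon\psi$, with $\mathfrak l=\mathfrak{gl}_N\otimes\mathbb R[\epsilon]/(\epsilon^2)$. It shows that $\psi$ extends to a $1$-cocycle of $\mathfrak g$. By Whitehead's lemma, $\psi=[T,\phi(\cdot)]$ for some matrix $T$. Since $\phi$ and $\psi$ have symmetric values, we may replace $T$ by its skew part.

Thus $\ker d_\phi\Psi$ is the tangent space of the compact orbit $O(N)\cdot\phi$. Near this orbit, the distance to it is therefore at most $C|\Psi|$. In particular, every bounded set meets only finitely many orbits of zeros of $\Psi$.

Choose $\gamma$ so that all zeros in the compact shell $\{||\phi|^2-e_0|\le\gamma\}$, if there are any, satisfy $|\phi|^2=e_0$. A smooth function that vanishes together with its differential at these zeros is at most $C|\Psi|^2$ on the shell.

By irreducibility of $\mathfrak p$, we have $\sum_j[[x,e_j],e_j]=cx$ for a constant $c>0$. Put $\phi_i=\phi e_i$ and $\Phi_0(\phi)_{ijk}=\frac12(\delta_{jk}\phi_i-\delta_{ik}\phi_j)$. Then
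$$h(\phi):=\langle\Psi(\phi),\Phi_0(\phi)\rangle=\sum_{i,j}|[\phi_i,\phi_j]|^2-c|\phi|^2 .$$
The gradient of $h$ with respect to $\phi_i$ is $4\sum_j[[\phi_i,\phi_j],\phi_j]-2c\phi_i$. At a zero of $\Psi$ this equals $2c\phi_i$.

So $|\phi|^2-e_0-h(\phi)/c$ vanishes with its differential at the zeros in the shell. Take $\Phi=\Phi_0/c+C\Psi$. ∎

## 5. Proof of Theorem B

### Step 1. Descent with a shrinking target

Put $\theta=1/(1+2C_1)$, so that $\theta C_1=(1-\theta)/2$. Choose $\varepsilon\in(0,\theta]$ with
$$\sqrt\varepsilon\Big(1+\sum_{j\ge0}(1-\theta^2)^{j/2}\Big)\le1 .$$
Take $t_0$ and $u_0$ from Lemma 6, and put $t_n=(1-\theta)^nt_0$. Let $u_n=(r_n,f_n)$ be obtained from $u_{n-1}$ by applying Lemma 4 in $Z_{t_n}$. All quantities attached to $u_n$ are computed in $Z_{t_n}$. For $n\ge1$ set
$$E_n=E_{t_n}(u_n),\qquad D_n=\mathbb E|\tau(u_n)|^2=\mathbb E\,d_{t_n}^2(u_n,u_{n-1}),\qquad B_n=E_n+D_n .$$

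We have $B_1\le\varepsilon$ and $\|r_n-r_{n-1}\|_2\le\sqrt{D_n}$. As long as $\|r_n\|_2\le1$, Lemmas 4 and 7 give
$$B_{n+1}\le E_{t_{n+1}}(u_n)=(1-\theta)E_n+\theta\,\mathbb E|\nabla r_n|^2\le(1-\theta)\big(B_n+B_n^2-\tfrac12D_n\big).$$
By induction, $B_n\le\varepsilon(1-\theta^2)^{n-1}$ and $\|r_n\|_2\le1$ for all $n$.

From now on, constants are independent of $n$. Put $b_n=B_n/t_n$ and $y_n=D_n/t_n$. Then
$$b_{n+1}\le(1+B_n)b_n-\tfrac12y_n .$$
Since $\sum B_n<\infty$, the sequence $b_n$ is bounded. So $B_n\le Ct_n$, and $b_{n+1}\le b_n-\frac12y_n+Ct_n$. It follows that $b_n$ has a limit $\beta$, and that
$$T_n:=\sum_{j\ge n}y_j\le2(b_n-\beta)+Ct_n .\tag{5}$$

The $r_n$ converge in $L^2$ at rate $C\sqrt{t_n}$. Their limit $r_\infty$ is a constant, by Lemma 1(a). Put
$$\delta_n=y_n+\sqrt{t_n},\qquad \ell_n=|du_n|/\sqrt{t_n},$$
so that $\ell_n^2=|\nabla r_n|^2/t_n+w(r_n)^2|df_n|^2$. Then $\sum\delta_n<\infty$, and Lemmas 3 and 7 give
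$$\frac{\mathbb E|\nabla du_n|^2+\mathbb E|\nabla r_n|^2}{t_n}+\operatorname{Var}\ell_n+\|r_n-r_\infty\|_2\le C\delta_n .\tag{6}$$
Since $\mathbb E\ell_n^2=b_n-y_n\to\beta$, we get $\mathbb E\ell_n\to\sqrt\beta$. Finally, (3) gives
$$|\nabla df_n|\le C\big(t_n^{-1/2}|\nabla du_n|+|\nabla r_n||df_n|\big)\qquad\text{where }|r_n-r_\infty|\le1 .\tag{7}$$

### Step 2. A gradient inequality

We claim that
$$b_n-\beta\le C\delta_n\qquad\text{for large }n.\tag{8}$$
We drop the index $n$ in the proof. Apply Lemma 8 with $e_0=\beta/w(r_\infty)^2$. Choose a smooth cutoff $\mathbb R^2\to[0,1]$ that equals $1$ near $(r_\infty,e_0)$ and is supported in
$$[r_\infty-1,r_\infty+1]\times[e_0-\gamma,e_0+\gamma].$$
Let $\zeta$ be its value at $(r,|df|^2)$.

The map $\Phi$ is equivariant under the holonomy groups of $X$ and $Y$, so it defines a parallel polynomial bundle map. Consider the invariant vector field
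$$W_i=-2\zeta\sum_{j,k}\langle\Phi(df)_{ijk},f_{jk}\rangle .$$
It is integrable, by (6) and (7). By (4),
$$\operatorname{div}W=\zeta\langle\Psi(df),\Phi(df)\rangle-2\sum\big\langle\nabla_i(\zeta\,\Phi(df)_{ijk}),f_{jk}\big\rangle .$$
On the support of the cutoff, $|df|$ is bounded. So Lemma 8 and (7) give
$$\operatorname{div}W\ge\zeta(|df|^2-e_0)-C\big(|\nabla du|^2/t+|\nabla r|^2\big).$$
Lemma 1(b) and (6) yield $\mathbb E\big(\zeta(|df|^2-e_0)\big)\le C\delta$. Moreover,
$$\zeta(\ell^2-\beta)\le|\nabla r|^2/t+C|r-r_\infty|+w(r_\infty)^2\,\zeta(|df|^2-e_0).$$
Hence $\mathbb E\big(\zeta(\ell^2-\beta)\big)\le C\delta$.

For large $n$, at any point where $\zeta\ne1$, one of the three quantities
$$|r-r_\infty|,\qquad|\nabla r|^2/t,\qquad(\ell-\mathbb E\ell)^2$$
exceeds a fixed positive constant. By (6), $\mu(\zeta\ne1)\le C\delta$. Therefore
$$\mathbb E\big((1-\zeta)\ell^2\big)\le2(\mathbb E\ell)^2\mu(\zeta\ne1)+2\operatorname{Var}\ell\le C\delta .$$
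Adding the two estimates gives $\mathbb E\ell^2-\beta\le C\delta$. This proves (8).

By (5) and (8), $T_n\le C(T_n-T_{n+1})+C\sqrt{t_n}$ for large $n$, with $C>1$. That is,
$$T_{n+1}\le(1-1/C)T_n+\sqrt{t_n}.$$
So $T_n$ decays exponentially, and
$$\sum_n\sqrt{y_n}<\infty .\tag{9}$$

### Step 3. The limit is totally geodesic

Fix $x\in X$. By (6) and (9), the following hold at $x$ for almost every $\omega$:
$$r_n\to r_\infty,\qquad\ell_n\to\sqrt\beta,\qquad\sum_nt_n^{-1/2}d_{t_n}(u_n,u_{n-1})<\infty .$$
For large $n$, the geodesic from $u_{n-1}(x)$ to $u_n(x)$ stays in $\{|r-r_\infty|\le1\}$. Hence
$$d_Y(f_n(x),f_{n-1}(x))\le Ct_n^{-1/2}d_{t_n}(u_n(x),u_{n-1}(x)).$$
So $f_n(x)$ converges almost surely.

Next fix a geodesic segment $\sigma$. By (6), almost surely
$$\sum_nt_n^{-1}\int_\sigma\big(|\nabla du_n|^2+|\nabla r_n|^2\big)<\infty .$$
So $r_n\to r_\infty$ and $\ell_n\to\sqrt\beta$ uniformly on $\sigma$. By (7), $\int_\sigma|\nabla df_n|\to0$. Since its endpoints converge, $f_n\circ\sigma$ converges to an affinely parametrized geodesic of speed at most $\sqrt{e_0}$.

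Apply this to all segments with endpoints in a countable dense subset of $X$ that is closed under midpoints. Almost surely, the limit on this subset extends to a Lipschitz, midpoint-preserving map $f_\omega:X\to Y$.

At a point $x$ of differentiability, $f_\omega\circ\exp_x=\exp_{f_\omega(x)}\circ\,d_xf_\omega$. So $f_\omega$ is smooth, and $\nabla df_\omega=0$. The speed bound also shows that $f_{n,\omega}(x)\to f_\omega(x)$ almost surely for each fixed $x\in X$. Hence $f^g=f$ almost everywhere for each $g$, and we obtain a totally geodesic section $f$ of $Y$.

### Step 4. The cocycle

Conjugating $\alpha$ by a Borel map, we may assume that $f_\omega(o)$ is the base point of $Y$. By (4), $\Psi(d_of_\omega)=0$. So $d_of_\omega$ extends to a representation $\pi_\omega$ of $\tilde G$.

Comparing along geodesics through $o$ shows that $f_\omega(gx)=\pi_\omega(g)f_\omega(x)$. It follows that the same construction at any other point of $X$ gives the same $\pi_\omega$. Equivariance of $f$ therefore gives
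$$\pi_{h\omega}(hgh^{-1})=\alpha(h,\omega)\pi_\omega(g)\alpha(h,\omega)^{-1}.$$

The matrix $\alpha(h,\omega)\pi_\omega(h)^{-1}$ conjugates $\pi_\omega$ to $\pi_{h\omega}$. It fixes the base point of $Y$, so it lies in $O(N)$. By ergodicity, almost all $\pi_\omega$ lie in one $O(N)$-orbit. After a further Borel conjugation with values in $O(N)$, we have $\pi_\omega=\pi$. This proves the theorem for $GL_N(\mathbb R)$, with $K_0$ the centralizer of $\pi$ in $O(N)$.

Finally, let the original $\alpha$ take values in $J$, and let $b$ be the conjugating map just found. Put $z(\omega)=b(\omega)^{-1}J\in GL_N(\mathbb R)/J$. Then $z(g\omega)\in\pi(g)K_0z(\omega)$, so the $K_0$-average of the law of $z$ is $\pi$-invariant.

By Chevalley's theorem and Borel density, $z(\omega)$ is almost surely fixed by $\pi$. By ergodicity it lies in a single orbit $K_0aJ$. Choose a Borel map $k:\Omega\to K_0$ with $z(\omega)=k(\omega)aJ$. Then $bka$, $a^{-1}\pi a$ and $a^{-1}K_0a\cap J$ have the required properties. ∎

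## 6. Proof of Theorem A

Let $d=\dim M$, and let $P$ be the frame bundle. The connection gives a $G$-invariant parallelism $(V_i)$ of $P$, consisting of standard horizontal fields and fundamental vertical fields. Each $V_i$ is complete.

Let $\mathcal F$ be the smallest vector space of functions on $P$ that is stable under all the $V_i$ and contains:

* the structure functions $c_{ij}^k$, defined by $[V_i,V_j]=\sum c_{ij}^kV_k$;
* the components of the tensor $m^{\otimes2}$ and of the tensors in $\mathcal T$;
* the components of the vector fields generating the $G$-action.

It is a countable union of finite-dimensional $G\times GL_d(\mathbb R)$-modules.

### Step 1. A group centralizing the action

Put
$$\mathcal N_p=\{v\in T_pP:vF=0\text{ for all }F\in\mathcal F\}.$$
The set $P'$ where $\dim\mathcal N_p$ is minimal is the frame bundle of a nonempty open invariant set $U\subset M$. This set is connected, because $G$ is connected and has a dense orbit.

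The dimension of $\mathcal N_p$ is determined by the numbers $V_iF(p)$. So *a common level set of $\mathcal F$ that meets $P'$ is contained in $P'$*. On $P'$, the distribution $\mathcal N$ is locally the kernel of a submersion formed by finitely many members of $\mathcal F$. Hence these level sets are submanifolds, and their components are the leaves of $\mathcal N$.

We construct local symmetries in the classical way (compare [N]). Define a connection on $TP$ by $D_{V_i}\xi=[V_i,\xi]$. It preserves $\mathcal N$ over $P'$. Its curvature sends $(V_i,V_j,\xi)$ to $-\sum(\xi c_{ij}^k)V_k$, so it is flat on $\mathcal N$.

The local parallel sections of $\mathcal N$ are exactly the lifts of local vector fields that preserve $\nabla$, $m$ and $\mathcal T$ and commute with $\mathfrak g$. These fields therefore extend to the universal cover $q:\tilde U\to U$. They form a finite-dimensional Lie algebra $\mathfrak h$, which spans $\mathcal N$ at every point of the frame bundle $\tilde P$ of $\tilde U$.

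*Every $\xi\in\mathfrak h$ is complete.* Let $\lambda:[-\epsilon,\epsilon]\to\tilde P$ be an integral curve of $\xi$. Suppose that the flow of $\pm V_i$ through $\lambda(0)$ exists in $\tilde P$ for times in $[0,T]$. We show that it then exists through every point of $\lambda$.

As long as this flow exists, it carries $\lambda$ to integral curves of $\xi$, on which all $F\in\mathcal F$ are constant. Suppose that there is a first time $t_*\le T$ at which it fails to exist. By continuity, the complete flow on $P$ at time $t_*$ carries the projection of $\lambda$ into a single level set. This level set meets $P'$, so it lies in $P'$. Lifting through the covering $\tilde P\to P'$ gives a contradiction.

The flows of the $V_i$ act transitively on each component of $\tilde P$, and each component projects onto $\tilde U$. So the flow of $\xi$ exists on all of $\tilde U$ for a uniform time, and $\xi$ is complete.

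By Palais' theorem, $\mathfrak h$ integrates to a connected Lie group $H$ of diffeomorphisms of $\tilde U$. It preserves all the given structures and commutes with $\tilde G$. It acts freely on $\tilde P$, and its orbits there are the leaves of $\mathcal N$.

Let $\Gamma$ be the deck group of $q$, and put $\Gamma_0=\Gamma\cap H$. An affine map is determined by its value on one frame. So for $\tilde p\in\tilde P$, the map $h\mapsto h\tilde p$ identifies the corresponding leaf in $P'$ with $\Gamma_0\backslash H$.

### Step 2. Ergodic measures on $U$ are homogeneous

Let $\mu$ be an ergodic $G$-invariant probability on $U$. Apply Theorem B to the derivative cocycle. We obtain $\pi:\tilde G\to GL_d(\mathbb R)$, a compact group $K_0$ centralizing $\pi$, and a measurable frame field $\sigma$ with
$$g\sigma(x)\in\sigma(gx)\pi(g)K_0 .$$
The twisted action
$$g*p=g\,p\,\pi(g)^{-1}$$
preserves the image of $\mu\times\mathrm{Haar}_{K_0}$ under $(x,k)\mapsto\sigma(x)k$. Choose an ergodic component $\nu$ that projects to $\mu$.

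Apply Borel density to the evaluation maps from $P$ to the duals of the finite-dimensional submodules of $\mathcal F$. It shows that every $F\in\mathcal F$ is constant on $\nu$-almost every twisted orbit. By ergodicity, $\nu$ is carried by one level set. Since a level set has countably many components, $\nu$ is carried by one invariant leaf $\Gamma_0\backslash H$.

The lifted twisted action commutes with $H$. So it has the form
$$g*h\tilde p=h\rho(g)^{-1}\tilde p$$
for a homomorphism $\rho:\tilde G\to H$. By the theorems of Moore and Ratner, we can choose $\tilde p$ so that $\nu$ is Haar measure on $(S\cap\Gamma)\backslash S$. Here $S\le H$ is a closed connected subgroup containing $\rho(\tilde G)$.

Call $(S,\rho)$ a *model pair* if $S\le H$ is closed and connected, $S\cap\Gamma$ is a lattice in $S$, and $\rho:\tilde G\to S$ is a homomorphism acting ergodically on $(S\cap\Gamma)\backslash S$. Put
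$$\operatorname{Fix}_\rho=\{x\in\tilde U:gx=\rho(g)^{-1}x\text{ for all }g\in\tilde G\}.$$
We have shown that every ergodic probability on $U$ is carried by $q(S\cdot\operatorname{Fix}_\rho)$ for some model pair.

### Step 3. Some model group has an open orbit

By Ratner's countability theorem, only countably many groups $S$ occur. For each of them, there are only countably many $S$-conjugacy classes of homomorphisms $\rho$, because these classes are open by Whitehead's lemma. The set $S\cdot\operatorname{Fix}_\rho$ depends only on $S$ and the class of $\rho$.

By ergodic decomposition of $m|_U$, one of these sets has positive volume. Fix the corresponding pair $(S,\rho)$, and put $\Lambda=S\cap\Gamma$.

The set $\operatorname{Fix}_\rho$ is the fixed set of a group of affine maps, so it is a countable union of submanifolds. Sard's theorem, applied to $S\times\operatorname{Fix}_\rho\to\tilde U$, shows that $S\cdot\operatorname{Fix}_\rho$ has nonempty interior $O$. We have
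$$g\cdot sx=s\rho(g)^{-1}x\qquad(x\in\operatorname{Fix}_\rho).\tag{10}$$
So $O$ is invariant under $S$ and under $\tilde G$.

For $x\in O$, let $\mu_x$ be the image of Haar probability under $\Lambda s\mapsto q(sx)$. It depends only on the orbit $Sx$. By (10), it is $G$-invariant and ergodic. For $\varphi\in C_c(M)$, the function $x\mapsto\mu_x(\varphi)$ is continuous, by dominated convergence.

Let $\varphi^*$ be the upper limit of the Birkhoff averages of $\varphi$ along a fixed nontrivial unipotent flow of $G$. For each $x\in O$, Moore's theorem gives $\varphi^*(q(sx))=\mu_{sx}(\varphi)$ for almost every $s\in S$. By Fubini's theorem,
$$\varphi^*(q(x))=\mu_x(\varphi)\qquad\text{for almost every }x\in O .$$

For $\gamma\in\Gamma$, the continuous functions $\mu_x(\varphi)$ and $\mu_{\gamma x}(\varphi)$ therefore agree on $O\cap\gamma^{-1}O$. So $\mu_x(\varphi)$ descends to a continuous $G$-invariant function on $q(O)$. This function is constant, because there is a dense orbit. By Birkhoff's theorem, the constant is the mean of $\varphi$ over $q(O)$.

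Thus every $\mu_x$ is normalized volume on $q(O)$. So $Sx$ has positive volume, and it is open.

Choose $x_0\in O\cap\operatorname{Fix}_\rho$, and let $L$ be its stabilizer in $S$. The group $\Lambda$ acts properly on $S/L=Sx_0$, so $L$ acts properly on $\Lambda\backslash S$. This action preserves a finite measure, so $L$ is compact.

By (10), $\rho(\tilde G)$ normalizes $L$. Since the identity component of $\operatorname{Aut}(L)$ is compact, $\rho(\tilde G)$ centralizes $L$.

### Step 4. The open orbit is geodesically complete

Let $c:[0,1)\to Sx_0$ be a geodesic with $c(0)=x_0$ and initial velocity $v$. Since $M$ is complete, the map
$$\Xi_t(s)=\exp\big(t\,dq(s_*v)\big)\in M$$
is smooth on $\mathbb R\times S$. For $0\le t<1$ it equals $q(s\,c(t))$. Put $\bar c(t)=\Xi_t(e)$ and
$$A_t=d_e\Xi_t:\mathfrak s\to T_{\bar c(t)}M .$$
We claim that $A_1$ is surjective.

Fix an inner product on $\mathfrak s$, and a Riemannian metric on $M$ with volume density $m$. Let $\xi_1,\dots,\xi_k$ be a basis of the Lie algebra $\mathfrak l$ of $L$. For $t<1$ write $c(t)=s_tx_0$. Then
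$$A_t=d(q\circ s_t)\circ\operatorname{ev}_{x_0}\circ\operatorname{Ad}(s_t)^{-1},$$
where $\operatorname{ev}_{x_0}:\mathfrak s\to T_{x_0}\tilde U$ is evaluation. The map $q\circ s_t$ preserves $m$, and $S$ is unimodular because it has a lattice. Hence
$$\sqrt{\det(A_tA_t^*)}=\mathrm{const}\cdot\|\operatorname{Ad}(s_t)(\xi_1\wedge\dots\wedge\xi_k)\|,\tag{11}$$
with a positive constant.

The Killing form of $\mathfrak s$ is negative definite on $\mathfrak l$, because $L$ is compact and acts faithfully on $\mathfrak s/\mathfrak l$. So the induced Ad-invariant quadratic form on $\Lambda^k\mathfrak s$ is nonzero on $\xi_1\wedge\dots\wedge\xi_k$. The right side of (11) is therefore bounded away from zero. This proves the claim.

We can now choose a smooth path $\xi:[0,1]\to\mathfrak s$ with $A_t\xi(t)=\bar c\,'(t)$. Solve $s'(t)s(t)^{-1}=\xi(t)$ on $[0,1]$, with $s(0)=e$. Then $c(t)=s(t)x_0$ for $t<1$. So $c$ has a limit in $Sx_0$, and it extends past time $1$ by lifting $\bar c$.

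A connection-preserving local diffeomorphism from a connected, geodesically complete manifold to a connected manifold is a covering [H]. Apply this to $Sx_0\to M$ and to $Sx_0\to\tilde U$. We get $U=M$ and $\tilde M=S/L$.

Since $\Lambda\backslash S/L$ has finite volume, $\Lambda$ has finite index in $\Gamma$. Statement 2 is (10). Finally, normalized volume equals $\mu_{x_0}$, which is ergodic. ∎

## 7. Complements

### The low-dimensional list

Let $G=Sp(k,l)$ with $n=k+l\ge3$, and suppose that the action is isometric and $0<\dim M\le n(2n+5)$. We recover the list of [SM], now for smooth actions.

Decompose $\mathfrak s=\mathfrak g\oplus\mathfrak l\oplus V$ as a $G\times L$-module, so that $\dim V\le4n$. By [SM, §2], the $G$-module $V$ is trivial or is $\mathbb H^{k,l}$. In either case $\mathfrak g\perp V$ for the metric at $x_0$.

If $[V,V]\subset\mathfrak l\oplus V$, then $\mathfrak l\oplus V$ is an ideal. The universal cover of $S$ is then a semidirect product $S_1\rtimes G$, and $(g,y)\mapsto gy$ is an isometry $G\times S_1x_0\to\tilde M$.

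Otherwise $V=\mathbb H^{k,l}$ and $\mathfrak l\subset\mathfrak{sp}(1)$. Let $\Omega_{\mathfrak g}+\Omega_1:\Lambda^2V\to\mathfrak g\oplus\mathfrak{sp}(1)$ be the bracket of $\mathfrak{sp}(k,l+1)$. By the decomposition of $\Lambda^2V$ in [SM, §2], the bracket of $\mathfrak s$ on $V$ is $a\Omega_{\mathfrak g}+T\Omega_1$, with $a\ne0$ and $T:\mathfrak{sp}(1)\to\mathfrak l$ linear.

Comparing the two Jacobi identities on $\mathbb H$-independent triples gives $T=a\cdot\mathrm{id}$. Hence $\mathfrak l=\mathfrak{sp}(1)$, and $\mathfrak s$ is $\mathfrak{sp}(k,l+1)$ or $\mathfrak{sp}(k+1,l)$ according to the sign of $a$. The metric is a multiple of the Killing form on each of $\mathfrak g$ and $V$.

### The converse

Every manifold $\Lambda\backslash S/L$ with an action as in Theorem A carries an invariant finite volume and an invariant complete connection. One takes the canonical connection of a complement to $\mathfrak l$ that is invariant under $L$ and $\rho(\tilde G)$. So, up to finite covers, Theorem A characterizes the double coset actions that have a dense orbit.

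### Property (T) is necessary

Let $G=SO_0(n,1)$ or $SU(n,1)$. By results of Millson and Kazhdan, some torsion-free cocompact lattice $\Theta<G$ surjects onto $\mathbb Z$. Let $\Theta$ act on $\mathbb T^2$ through the powers of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, which preserve a flat Lorentz metric. Then $(G\times\mathbb T^2)/\Theta$ is a compact, complete pseudo-Riemannian manifold with an ergodic isometric $G$-action. The unstable direction gives an invariant line field, which is expanded by an element fixing the point $[e,0]$.

This cannot happen in a double coset model. There, an invariant line field gives an equivariant map $\Lambda\backslash S\to\mathbb P(\mathfrak s/\mathfrak l)$. By Borel density its values are lines fixed by $\tilde G$, and $\tilde G$ acts trivially on such lines. So the action preserves a norm on the line field. Thus Theorem A fails for these groups.
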